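\documentclass[reqno,oneside,11pt,letterpaper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\p}{\partial}
\newcommand{\dvol}{\,d\mathrm{vol}_g}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
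\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\wres}{wres}
\DeclareMathOperator{\Wres}{Wres}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[A Lorentzian trace theorem]{A Lorentzian trace theorem: the Einstein--Hilbert action from the eigenvalues of the causal propagator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every globally hyperbolic spacetime, the dynamical residue of the Feynman propagator is determined by the eigenvalues of compact self-adjoint operators, obtained by localizing the causal propagator with a smooth weight. The zeta function of these eigenvalues continues meromorphically, and in dimension four its residue at $1$ is the Einstein--Hilbert action. If the weight is positive on a Cauchy surface, this action is the coefficient of $\log N$ in the sum of the $N$ largest eigenvalues, as in Connes' trace theorem. No self-adjoint extension of the wave operator, choice of state or assumption at infinity is needed. We also treat squares of Dirac operators on spatially compact spacetimes, recover all integrated Hadamard coefficients, and obtain a Weyl law for the Sorkin--Johnston operator.
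\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and main results}
On a closed Riemannian manifold, the integrated heat coefficients of the Laplacian can be reached in three ways. They are residues of the zeta function of Minakshisundaram--Pleijel \cite{MP} and Seeley \cite{Seeley}. They are residues in the sense of Guillemin \cite{Gui85} and Wodzicki \cite{Wod}, read off from symbols. Finally, they govern the logarithmic divergence of sums of eigenvalues, the basic instance being Connes' trace theorem \cite{Connes}. Since one of these coefficients is the total scalar curvature \cite{Kastler,KW}, the Einstein--Hilbert action is a function of a spectrum. This is the starting point of the spectral action principle of Chamseddine--Connes \cite{CC}.

In Lorentzian signature, Dang--Wrochna \cite{DW1,DW2} found counterparts of the first two descriptions. Assuming that the wave operator $\square_g$ has a self-adjoint extension whose resolvent has Feynman wavefront set, they showed that the on-diagonal kernel of $(\square_g-i\varepsilon)^{-\alpha}$ is meromorphic in $\alpha$. They also identified its residues with \emph{dynamical residues} $\res_X$, which are defined by scaling a Schwartz kernel towards the diagonal along an Euler vector field $X$.

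The third description has no counterpart in that theory, because there are no eigenvalues to sum. The zeta function density is built from a kernel and is not a function of the spectrum of $\square_g$. Moreover, the hypothesis on the resolvent is global and has been verified only under asymptotic assumptions. Even essential self-adjointness can fail on a complete, globally hyperbolic spacetime \cite{Kam}.

In this paper we show that both difficulties disappear if one takes the eigenvalues of the \emph{causal propagator}. Let $(M,g)$ be a globally hyperbolic spacetime of dimension $n\geqslant2$ and signature $(-,+,\dots,+)$. Let $P$ be a normally hyperbolic operator on a vector bundle $\cF$ of rank $r$, i.e.\ $P=-\tr_g\nabla^2+W$ for a connection $\nabla$ and an endomorphism $W$. The main example is the scalar operator $P=\square_g+m^2$. We call $P$ \emph{symmetric} if it is formally self-adjoint for a positive definite Hermitian metric on $\cF$. Let $G_\ret$, $G_\adv$ be its retarded and advanced Green operators \cite{BGP}. For a bounded, compactly supported function $V\geqslant 0$ we set
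\begin{equation}\label{eq:K}
K_V=V^{\frac12}\,E\,V^{\frac12},\qquad E=i(G_\adv-G_\ret).
\end{equation}
This is a compact operator on $L^2(M;\cF)$, and it is self-adjoint if $P$ is symmetric. We denote by $\lambda_1,\lambda_2,\dots$ its non-zero eigenvalues, repeated with algebraic multiplicity and ordered by decreasing modulus.

\begin{definition}
A \emph{weight} is a non-zero function $0\leqslant V\in C_{\rm c}^\infty(M)$. It is \emph{flat} if $V^\delta$ is smooth for all $\delta>0$, and \emph{global} if $V>0$ on some Cauchy surface.
\end{definition}

For instance, $e^{-1/f}$ is flat for every weight $f$, and on any spacetime there are flat weights equal to $1$ on a given compact set. Global weights exist exactly when the Cauchy surfaces are compact.

Two geometric quantities enter our results. The first consists of the Hadamard coefficients $u_k=u_k(x,x)$ of $P$. We normalize them like heat coefficients, so that $u_0=1$ and $u_1=\frac16R_g-W$, where $R_g$ is the scalar curvature. The second lives on the symplectic manifold $\cN$ of null bicharacteristics of $p=g^{-1}(\xi,\xi)$. With $s$ denoting the parameter of the Hamilton flow of $p$, we set
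\begin{equation}\label{eq:w}
\ell_V(\gamma)=\int V(\gamma(s))\,ds,\qquad w(V)=\frac{r}{(2\pi)^{n-1}}\vol\{\gamma\in\cN \mid \ell_V(\gamma)>1\}.
\end{equation}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be globally hyperbolic, let $P$ be symmetric, and let $V$ be a flat or global weight. Then the series
\[
\zeta_V(\alpha)=\sum_j|\lambda_j|^\alpha
\]
converges for $\Re\alpha>n-1$ and continues meromorphically to $\Re\alpha>0$. Its poles there are simple and lie in $\{n-1,n-3,\dots\}$. The residue at $n-1$ is $(n-1)w(V)$, and if $n$ is even,
\begin{equation}\label{eq:main}
\res_{\alpha=1}\zeta_V(\alpha)=\frac{4}{(4\pi)^{n/2}}\int_M V\tr u_{\frac n2-1}\dvol.
\end{equation}
Furthermore, for all $\varepsilon>0$, as $\tau\to0^+$,
\begin{equation}\label{eq:heat}
\sum_je^{-\tau/|\lambda_j|}=\sum_{k=1}^{n-1}(k-1)!\,\big(\res_{\alpha=k}\zeta_V\big)\,\tau^{-k}+O(\tau^{-\varepsilon}).
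\end{equation}
\end{theorem}

For scalar $P=\square_g-z$, the dynamical residue of the Feynman parametrix $G_{\rm F}$ is computed in \cite[\S4.3]{DW2} and equals $2i(4\pi)^{-n/2}u_{n/2-1}$. In that case \eqref{eq:main} therefore reads
\begin{equation}\label{eq:dyn}
\res_{\alpha=1}\sum_j|\lambda_j|^\alpha=-2i\int_MV\,(\res_XG_{\rm F})\dvol .
\end{equation}
So the dynamical residue is a spectral invariant in the literal sense. In dimension four and for $P=\square_g+m^2$, \eqref{eq:heat} becomes
\begin{equation}\label{eq:EH}
\boxed{\ \sum_je^{-\tau/|\lambda_j|}=\frac{6\,w(V)}{\tau^3}+\frac{1}{24\pi^2\tau}\int_MV\,(R_g-6m^2)\dvol+O(\tau^{-\varepsilon}).\ }
\end{equation}
The second coefficient is the Einstein--Hilbert action with cosmological constant $3m^2$. In particular, it is stationary under variations of $g$ supported in the interior of $\{V=1\}$ if and only if Einstein's equations hold there. Formula \eqref{eq:EH} applies to all globally hyperbolic spacetimes, including black hole, big bang and de Sitter spacetimes.

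For global weights, no smoothing of the sum is necessary, and we obtain a formula of the same type as Connes' trace theorem.

\begin{theorem}\label{thm:connes}
Suppose $n=4$, $P$ is symmetric and $V$ is a global weight. Then as $N\to\infty$,
\[
\sum_{j\leqslant N}|\lambda_j|=\frac32\,w(V)^{\frac13}N^{\frac23}+\frac{\log N}{12\pi^2}\int_MV\tr u_1\dvol+O(1).
\]
\end{theorem}

The square of a Lorentzian Dirac operator is normally hyperbolic, but in general it is formally self-adjoint only for an indefinite form. It is covered by the next result.

\begin{theorem}\label{thm:dirac}
Let $P$ be any normally hyperbolic operator and let $V$ be a global weight. For all $m^2\in\cc$ outside a discrete set, the eigenvalues $\lambda_j$ associated with $P+m^2$ satisfy $\arg\lambda_j^2\to0$, and $\zeta_V(\alpha)=\sum_j(\lambda_j^2)^{\alpha/2}$ continues meromorphically from $\Re\alpha>n-1$ to $\cc$. Its poles and residues in $\Re\alpha>0$ are as in Theorem \ref{thm:main}, with $u_k$ the Hadamard coefficients of $P+m^2$.
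\end{theorem}

By varying the mass one gets every Hadamard coefficient, in even and odd dimensions. We write $\zeta_V(\alpha;m^2)$ for the zeta function associated with $P+m^2$.

\begin{corollary}\label{cor:all}
Let $q\geqslant0$ be an integer such that $l=\frac{n+q}2-1$ is an integer. In the setting of Theorem \ref{thm:main} for all real $m^2$, and in that of Theorem \ref{thm:dirac} for $m^2$ outside a discrete set,
\[
\res_{\alpha=1}\sum_{k\in\zz^q}\zeta_V\big(\alpha;m^2+|k|^2\big)=\frac{4(2\pi)^q}{(4\pi)^{l+1}}\sum_{j=0}^l\frac{(-m^2)^{l-j}}{(l-j)!}\int_MV\tr u_j\dvol ,
\]
where the sum is continued from large $\Re\alpha$. Hence the eigenvalues, as functions of the mass, determine $\int_MV\tr u_j\dvol$ for all $j$.
\end{corollary}

For $n=4$, $q=2$ and $P$ the square of a twisted Dirac operator, the right-hand side combines the three coefficients $u_0,u_1,u_2$ that make up the bosonic spectral action of \cite{CC}, including its Yang--Mills term.

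Finally, the leading asymptotics hold for rough weights, such as the indicator function of a causal diamond.

\begin{corollary}\label{cor:weyl}
Let $P$ be symmetric, and let $V\geqslant0$ be bounded, compactly supported and continuous almost everywhere. Then
\[
\lim_{\lambda\to0^+}\lambda^{n-1}\,\#\{j\mid|\lambda_j|>\lambda\}=w(V).
\]
\end{corollary}

We point out the limits of these results. In contrast with the Riemannian case, the leading coefficient $w(V)$ is not local if $n\geqslant3$. Formula \eqref{eq:main} fails for discontinuous weights, see \S\ref{ss:model}. Theorems \ref{thm:connes} and \ref{thm:dirac} are proved only for compact Cauchy surfaces.

\subsection{Summary}
In \S\ref{s:red} we show that, up to negligible errors, the spectrum of $K_V$ is that of two pseudodifferential operators $T_\pm$ of order $-1$ on a Cauchy surface. Their principal symbol is the light ray transform $\ell_V$. A model that can be solved by hand is given in \S\ref{ss:model}.

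The lower order symbols of $T_\pm$ are complicated integrals along light rays. The main observation, made in \S\ref{s:res}, is that the Guillemin--Wodzicki residue of $T_\pm$ is nevertheless local. Being a trace, it is unchanged by the time evolution, so it can be computed slice by slice. On each slice it is the logarithmic coefficient of the Feynman parametrix, which is what the dynamical residue measures.

For a flat weight, $T_\pm$ is in general not elliptic, since $\ell_V$ vanishes on the light rays that miss $\supp V$. Seeley's theory then does not apply. In \S\ref{s:deg} we prove a substitute for operators whose symbol degenerates to infinite order. The results stated above are deduced in \S\ref{s:proofs}.

\subsection{Bibliographical remarks}
The zeta function densities of \cite{DW1,DW2} have been extended to Dirac operators on small perturbations of Minkowski space by Dang--Vasy--Wrochna \cite{DVW}, and to odd dimensions and other signatures on scattering manifolds by Sadat Kyaee \cite{Kyaee}. Zeitoun \cite{Zeitoun} treats asymptotically de Sitter spaces, using a Feynman inverse in place of the resolvent. Ronge \cite{Ronge} expresses Hadamard coefficients through Green operators. These results concern kernels rather than eigenvalues.

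The closest results on eigenvalues require a symmetry or a low dimension. On stationary, spatially compact spacetimes, Strohmaier--Zelditch \cite{SZ1,SZ2} obtain a Weyl law and curvature invariants from the spectrum of the Killing field acting on solutions; the manifold $\cN$ plays the same role there as here. On surfaces, Finster--M\"uller \cite{FM} extract geometric information from the fermionic signature operator.

When $V$ is an indicator function, $K_V$ is the operator used to define the Sorkin--Johnston state \cite{AAS,FV}. Smooth weights were introduced by Brum--Fredenhagen \cite{BF} in order to obtain Hadamard states. Lorentzian spectral geometry based on propagators was proposed in the context of causal sets by Yazdi--Kempf \cite{YK}. The density of the eigenvalues has been computed in examples and, to our knowledge, conjectured in general in that literature. We claim no priority for the form of the leading term in Corollary \ref{cor:weyl}. For smooth $V$, that term also follows from our reduction and the theorem of Birman--Solomyak \cite{BS}.

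Among our tools, the splitting of the wave evolution in \S\ref{ss:split} is standard, see Junker \cite{Junker} and G\'erard--Wrochna \cite{GW}. The idea that operators associated with a flow-out behave like pseudodifferential operators on the space of leaves, and have a residue trace, goes back to Guillemin--Sternberg \cite{GS} and Guillemin \cite{Gui93}. The parity argument in \S\ref{ss:parity} is that of the odd class of Kontsevich--Vishik \cite{KV}.

\section{Reduction to a Cauchy surface}\label{s:red}

\subsection{Notation}
We set $d=n-1$. On a closed $d$-dimensional manifold $\Sigma$, we denote by $\Psi^m$ the classical pseudodifferential operators of order $m$ acting on sections of a vector bundle. The sign $\equiv$ means equality modulo operators with smooth kernel, smoothly in any time parameters. If $q_{-d}$ is the component of degree $-d$ of the symbol of $Q\in\Psi^m$, we set
\[
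\wres Q=\frac1{(2\pi)^d}\Big(\int_{|\xi|=1}\tr q_{-d}(x,\xi)\,d\xi\Big)|dx|,\qquad\Wres Q=\int_\Sigma\wres Q .
\]
We use two classical facts \cite{Gui85,Wod,CM}. First, $\Wres$ vanishes on commutators. Second, for integer $m$, the kernel of $Q$ near the diagonal is a finite sum of terms homogeneous in $x-y$, plus $-c(x)\log|x-y|+O(1)$, and $\wres Q=\tr c(x)\,|dx|$.

We write $s_j$ for singular values, $\fS_p$ for the Schatten classes, and $\fS_0=\bigcap_{p>0}\fS_p$. If $Q\in\Psi^{-m}$ with $m>0$, then $s_j(Q)\leqslant cj^{-m/d}$, where $c$ is controlled by finitely many seminorms of $Q$. Operators with smooth, compactly supported kernel belong to the ideal $\fS_0$.

\subsection{The Einstein static universe as a model}\label{ss:model}
Let $M=\rr\times\mathbb S^3$ and $P=\square_g+m^2$ with $m>0$. Let $V=V(t)$ and $a=\int V\,dt$. The frequencies are $\omega_k=(k^2-1+m^2)^{1/2}$, $k\geqslant1$, with multiplicity $k^2$. On each mode, $E$ has kernel $(2\omega_k)^{-1}(e^{-i\omega_k(t-s)}-e^{i\omega_k(t-s)})$. So $K_V$ has rank two on that mode, with eigenvalues
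\[
\pm\frac1{2\omega_k}\big(a^2-|\widehat V(2\omega_k)|^2\big)^{\frac12}.
\]
If $V$ is smooth, $\widehat V$ decays rapidly. Expanding $2\sum_kk^2(a/2\omega_k)^\alpha$ in powers of $k^{-2}$ gives $\res_{\alpha=1}\zeta_V=\frac a2(1-m^2)$. This agrees with \eqref{eq:main}, since $R_g=6$ and $\vol\mathbb S^3=2\pi^2$.

Now let $m=1$ and let $V$ be the indicator function of $[0,a]$, with $a\notin\pi\zz$. Then $|\widehat V(2k)|^2=k^{-2}\sin^2ka$, and the residue at $1$ is $-1/(4a)$ although $u_1=0$. Some smoothness of $V$ is therefore necessary in Theorem \ref{thm:main}.

\subsection{Normal form}
From now on, $V$ is a weight and $P$ is normally hyperbolic. By \cite{BSa} we can write $M=\rr\times\Sigma$ and $g=-\beta^2dt^2+h_t$, where the slices are Cauchy surfaces. Fix a compact interval $I\ni0$ with $\supp V\subset\mathring I\times\Sigma$.

We can assume that $\Sigma$ is closed. Indeed, the part of $J^+(\supp V)\cup J^-(\supp V)$ in $I\times\Sigma$ is compact, so it lies in $I\times O$ for some relatively compact open set $O$. Embed a neighborhood of $\overline O$ in a closed manifold by doubling. Then extend $\beta$, $h_t$, $\cF$, $\nabla$ and $W$ from $I\times O$, preserving symmetry if $P$ is symmetric. By finite speed of propagation and uniqueness for the Cauchy problem, this does not change $K_V$. It also does not change $w(V)$, or $u_k$ on $\supp V$.

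Identify $\cF$ over different slices by parallel transport along $\p_t$. Fix a smooth positive density $dx$ on $\Sigma$, write $d\mathrm{vol}_g=\rho\,dt\,dx$, and let $\kappa=\beta\rho^{-1/2}$. The part of $\rho P$ containing time derivatives is $\p_t\kappa^{-2}\p_t$. Hence
\[
\widetilde P:=\kappa\rho\,P\,\kappa=\p_t^2+A(t),
\]
where $A(t)$ is a differential operator on $\Sigma$ with scalar principal symbol $\omega^2$, $\omega=\beta|\xi|_{h_t}$. If $P$ is symmetric, then so is $A(t)$ on $L^2(\Sigma,dx)$.

The Green operators of $P$ and $\widetilde P$ are related by $G=\kappa\widetilde G\kappa\rho$. Consequently, multiplication by $\rho^{1/2}$ identifies $K_V$ with the operator
\[
K=v^{\frac12}\widetilde Ev^{\frac12}\ \text{ on }L^2(I\times\Sigma,dt\,dx),\qquad v=\beta^2V.
\]
Let $\cU(t,s)$ be the evolution of the Cauchy data $(u,i\p_tu)$ of solutions of $\widetilde Pu=0$. Set $\pi(f_0,f_1)=f_0$ and $\iota f=(0,f)$. As an operator-valued kernel in time,
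\begin{equation}\label{eq:Eform}
\widetilde E(t,s)=\pi\,\cU(t,s)\,\iota,\qquad\widetilde G_\ret(t,s)=i\,\mathbf 1_{t>s}\,\widetilde E(t,s).
\end{equation}

\subsection{Splitting of the evolution}\label{ss:split}

\begin{lemma}\label{lem:B}
There are smooth families $B_\pm(t)\in\Psi^1$, $t\in I$, with principal symbols $\pm\omega$, such that
\begin{equation}\label{eq:ricc}
i\p_tB_\pm+B_\pm^2\equiv A
\end{equation}
and $B_+-B_-$ has an inverse $C(t)\in\Psi^{-1}$. They are unique modulo smoothing operators. If $P$ is symmetric, we can take $B_-=-B_+^*$ and $C>0$.
\end{lemma}

\begin{proof}
Adding $Y\in\Psi^{-j}$ to $B_\pm$ changes the left-hand side of \eqref{eq:ricc} by an element of $\Psi^{1-j}$ with principal symbol $\pm2\omega\,\sigma(Y)$. So \eqref{eq:ricc} can be solved order by order, in a unique way. If $A=A^*$, taking adjoints shows that $-B_+^*$ is also a solution.

Let $\Pi$ be the orthogonal projection on sufficiently many eigensections of a Laplacian. By G\r{a}rding's inequality, replacing $B_\pm$ by $B_\pm\pm c\Pi$ with $c$ large gives $\Re(B_+-B_-)\geqslant1$. The elliptic operator $B_+-B_-$ is then invertible.
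\end{proof}

Let $U_\pm(t,s)$ solve $i\p_tU_\pm=B_\pm(t)U_\pm$ with $U_\pm(s,s)=1$. Since $B_\pm$ has a real scalar principal symbol, these are Fourier integral operators, bounded on all Sobolev spaces. They are associated with the Hamilton flow $\Phi^\pm_{t,s}$ of $\pm\omega$.

We use Egorov's theorem \cite[Ch.~VIII]{Taylor} in the following form. If $Y\in\Psi^m$, then $U_\pm(s,t)YU_\pm(t,s)$ is a smooth family in $\Psi^m$. If moreover $\sigma(Y)$ is scalar, this family has principal symbol $\sigma(Y)\circ\Phi^\pm_{t,s}$.

The matrix
\[
S(t)=\begin{pmatrix}1&1\\B_+(t)&B_-(t)\end{pmatrix}
\]
is invertible, with $\pi S=(1,1)$ and $S^{-1}\iota f=(Cf,-Cf)$. By \eqref{eq:ricc} and Duhamel's formula,
\begin{equation}\label{eq:diag}
\cU(t,s)\equiv S(t)\diag\big(U_+(t,s),U_-(t,s)\big)S(s)^{-1}.
\end{equation}
In particular,
\begin{equation}\label{eq:Esplit}
\widetilde E\equiv E_+-E_-,\qquad E_\pm(t,s):=U_\pm(t,s)C(s).
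\end{equation}

\subsection{The reduced operators}
The central objects of the proof are
\begin{equation}\label{eq:T}
\boxed{\ T_\pm=\int_IU_\pm(0,t)\,C(t)\,v(t)\,U_\pm(t,0)\,dt\in\Psi^{-1}.\ }
\end{equation}
By Egorov's theorem, the principal symbol of $T_\pm$ is the scalar function
\[
\ell_\pm=\int_I\Big(\frac v{2\omega}\Big)(t,\cdot)\circ\Phi^\pm_{t,0}\,dt .
\]
The trajectories of $\Phi^\pm$ are the null bicharacteristics on which the momentum dual to $t$ equals $\mp\omega$. Taking their initial values identifies $\cN$ with two copies of $T^*\Sigma\setminus0$. Along the Hamilton flow of $p$ we have $|dt/ds|=2\omega/\beta^2$. Therefore $\ell_+$ and $\ell_-$ are the restrictions of $\ell_V$ to the two copies. In particular, $T_\pm$ is elliptic if $V$ is global.

\begin{proposition}\label{prop:red}
Let
\[
\cT_0=\int_I\cU(0,t)\,\iota\,v(t)\,\pi\,\cU(t,0)\,dt,\qquad\cT=S(0)^{-1}\cT_0S(0).
\]
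Then $\cT$, acting on $L^2(\Sigma)\oplus L^2(\Sigma)$, has the same non-zero eigenvalues as $K$, with the same algebraic multiplicities. Furthermore,
\begin{equation}\label{eq:off}
\int_IU_\pm(0,t)\,C\,v\,U_\mp(t,0)\,dt\equiv0,\qquad\cT\equiv\diag(T_+,-T_-).
\end{equation}
\end{proposition}

\begin{proof}
Consider the bounded operators
\[
\mathsf a=v^{\frac12}\pi\,\cU(\cdot,0)S(0),\qquad\mathsf bf=S(0)^{-1}\int_I\cU(0,s)\,\iota\,v^{\frac12}f(s)\,ds .
\]
By \eqref{eq:Eform}, $K=\mathsf a\mathsf b$ and $\cT=\mathsf b\mathsf a$. This gives the first claim.

Next, let $Y(t)\in\Psi^m$ be a smooth family, compactly supported in $\mathring I$, and set $Z=\mp iCY$. Then
\[
\p_t\big(U_\pm(0,t)ZU_\mp(t,0)\big)=U_\pm(0,t)\big(\p_tZ+iB_\pm Z-iZB_\mp\big)U_\mp(t,0),
\]
and the middle factor on the right equals $Y$ modulo $\Psi^{m-1}$. Hence in the integral $\int U_\pm(0,t)YU_\mp(t,0)\,dt$ we can replace $Y$ by a family of order $m-1$. Iterating, we see that the integral is smoothing. This proves the first identity in \eqref{eq:off}, and the second follows from it and \eqref{eq:diag}.
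\end{proof}

When $T_\pm$ is not elliptic, we need to know that its whole symbol vanishes together with $\ell_\pm$.

\begin{definition}\label{def:tame}
Let $T\in\Psi^{-1}$ have scalar principal symbol $\ell\geqslant0$. In local coordinates, let $t_j$ be the component of its symbol of degree $-1-j$. We call $T$ \emph{weakly elliptic} if for all $j$, $\nu$ and $\delta\in(0,1)$, locally uniformly,
\begin{equation}\label{eq:flat}
|\p_{x,\xi}^\nu t_j|\leqslant c_{j,\nu,\delta}\,\ell^{1-\delta}\quad\text{on }\{|\xi|=1\}.
\end{equation}
\end{definition}

By the composition formula, this property is preserved under conjugation by invertible elliptic operators.

\begin{lemma}\label{lem:weak}
If $V$ is flat or global, then $T_\pm$ is weakly elliptic.
\end{lemma}

\begin{proof}
For global weights, $\ell_\pm>0$ and there is nothing to prove. Suppose $V$ is flat. For any integer $N\geqslant1$, the function $\chi=v^{1/N}$ is smooth. Writing $U=U_\pm(t,0)$, the integrand in \eqref{eq:T} equals
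\[
(U^{-1}CU)\,(U^{-1}\chi U)^N .
\]
By Egorov's theorem, $U^{-1}\chi U\in\Psi^0$ has principal symbol $\chi_t:=\chi(t,\cdot)\circ\Phi^\pm_{t,0}$.

Expand the component of degree $-1-j$ of this product by the composition formula, and apply $\p^\nu$. In each resulting term, at most $2j+|\nu|$ factors are differentiated or of lower order. So on $\{|\xi|=1\}$ each term is $O(\chi_t^{N-2j-|\nu|})$, uniformly in $t$. Choose $N\geqslant(2j+|\nu|)/\delta$. By H\"older's inequality,
\[
|\p^\nu t_j|\leqslant c\int_I\chi_t^{N(1-\delta)}dt\leqslant c'\Big(\int_I\chi_t^N\,dt\Big)^{1-\delta}\leqslant c''\ell_\pm^{1-\delta}.\qedhere
\]
\end{proof}

In the symmetric case, the reduction can be made compatible with positivity.

\begin{lemma}\label{lem:F}
Suppose $P$ is symmetric. Define $F_\pm=v^{\frac12}U_\pm(\cdot,0)C(0)^{\frac12}$, acting from $L^2(\Sigma)$ to $L^2(I\times\Sigma)$, and let $F=(F_+,F_-)$. Then:
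\begin{enumerate}
\item $X_\pm:=F_\pm^*F_\pm\equiv C(0)^{-\frac12}T_\pm C(0)^{\frac12}$;
\item $F^*F-\diag(X_+,X_-)\in\fS_0$;
\item $K^2-(FF^*)^2\in\fS_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $C^{-1}=B_++B_+^*$. By \eqref{eq:ricc},
\[
i\p_t(C^{-1})\equiv B_+^{*2}-B_+^2=B_\pm^*C^{-1}-C^{-1}B_\pm .
\]
So the derivative of $U_\pm(t,0)^*C(t)^{-1}U_\pm(t,0)$ is smoothing, and therefore
\begin{equation}\label{eq:adj}
U_\pm(t,0)^*\equiv C(0)^{-1}U_\pm(0,t)C(t).
\end{equation}
This gives (1). Together with \eqref{eq:off} it gives $F_+^*F_-\equiv0$, which is (2).

By \eqref{eq:adj}, $E_\pm(t,s)\equiv U_\pm(t,0)C(0)U_\pm(s,0)^*$. Hence $K=F_+F_+^*-F_-F_-^*$ modulo $\fS_0$, while $FF^*=F_+F_+^*+F_-F_-^*$. In the squares of these two operators, the cross terms contain a factor $F_\pm^*F_\mp\in\fS_0$. This proves (3).
\end{proof}

\section{Equivalence of the dynamical and Guillemin--Wodzicki residues}\label{s:res}

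\subsection{Hadamard expansion}
A \emph{Feynman parametrix} is an operator $G_{\rm F}$ with the following two properties. First, $PG_{\rm F}-1$ has a smooth kernel. Second, $\mathrm{WF}'(G_{\rm F})$ is contained in the union of the diagonal and of the set of pairs of null covectors $(q,q')$ such that $q$ lies on the forward bicharacteristic from $q'$.

We use the following known result; see \cite{DH,Rad} for the scalar case and \cite{BaS,Lew} for vector bundles. Near the diagonal, every Feynman parametrix agrees with the Hadamard parametrix up to an error which can be made as regular as one wishes. For even $n$ this means in particular the following. Let $\sigma(x,y)$ be the signed squared geodesic distance. At spacelike separated points near the diagonal, the kernel of $G_{\rm F}$ with respect to $d\mathrm{vol}_g$ is
\begin{equation}\label{eq:had}
\frac i{(4\pi)^{n/2}}\bigg(\sum_{k=0}^{\frac n2-2}\big(\tfrac n2-2-k\big)!\;u_k(x,y)\Big(\frac\sigma4\Big)^{k+1-\frac n2}-u_{\frac n2-1}(x,y)\log\sigma\bigg)+O(1).
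\end{equation}

Scaling by $e^{-tX}$ changes $-\log\sigma$ into $-\log\sigma+2t+O(1)$. The dynamical residue is the coefficient of $t$ in the scaled kernel, restricted to the diagonal; this is the sign convention for which it agrees with $\wres$ on pseudodifferential operators. Thus $\res_XG_{\rm F}=2i(4\pi)^{-n/2}u_{n/2-1}$, in accordance with \cite{DW2}.

\subsection{Residue computation}

\begin{proposition}\label{prop:res}
If $n$ is even, then as densities on $\mathring I\times\Sigma$,
\begin{equation}\label{eq:slice}
\beta^2\,\wres C(t)\,dt=\frac2{(4\pi)^{n/2}}\tr u_{\frac n2-1}\dvol .
\end{equation}
In consequence,
\begin{equation}\label{eq:WresT}
\Wres T_\pm=\frac2{(4\pi)^{n/2}}\int_MV\tr u_{\frac n2-1}\dvol .
\end{equation}
\end{proposition}

\begin{proof}
\step1 We claim that $\widetilde G=\widetilde G_\ret+iE_-$ is a Feynman parametrix of $\widetilde P$. By \eqref{eq:ricc}, $\widetilde PE_-\equiv0$, so $\widetilde P\widetilde G\equiv1$. By \eqref{eq:Eform} and \eqref{eq:Esplit}, $\widetilde G=iE_-$ for $t<s$, and $\widetilde G\equiv iE_+$ for $t>s$.

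The set $\mathrm{WF}'(E_\pm)$ consists of pairs of points on a common trajectory of $\Phi^\pm$. Along the Hamilton flow of $p$, time increases on the trajectories of $\Phi^+$ and decreases on those of $\Phi^-$. This gives the required inclusion for $t\neq s$. Over $\{t=s\}$, both $\mathrm{WF}'(\widetilde G_\ret)$ and $\mathrm{WF}'(E_-)$ lie in the diagonal. This proves the claim.

\step2 It follows that $G_{\rm F}=\kappa\widetilde G\kappa\rho$ has the expansion \eqref{eq:had}. Distinct points of a slice are not causally related, so $\widetilde G_\ret$ vanishes near such pairs. Hence for $x\neq y$ in $\Sigma$, the kernel of $C(t)=E_-(t,t)$ with respect to $dx$ is
\[
C(t)(x,y)=-i\,\kappa(t,x)^{-1}\,G_{\rm F}(t,x;t,y)\,\kappa(t,y)^{-1}.
\]
On the slice, $\sigma=h_t(x-y,x-y)+O(|x-y|^3)$. So the negative powers of $\sigma$ in \eqref{eq:had} expand into homogeneous terms without logarithms, while $\log\sigma=2\log|x-y|+O(1)$. The logarithmic coefficient gives
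\[
\wres C(t)=2(4\pi)^{-n/2}\kappa^{-2}\tr u_{\frac n2-1}\,dx .
\]
Since $\beta^2\kappa^{-2}=\rho$, this is \eqref{eq:slice}.

\step3 For fixed $t$, the family $Y_\pm(s)=U_\pm(s,t)C(t)v(t)U_\pm(t,s)\in\Psi^{-1}$ satisfies
\begin{equation}\label{eq:heis}
i\p_sY_\pm=[B_\pm(s),Y_\pm],\qquad Y_\pm(t)=C(t)v(t).
\end{equation}
So $\Wres Y_\pm(s)$ does not depend on $s$. Comparing $s=0$ with $s=t$ and integrating in $t$, we get
\[
\Wres T_\pm=\int_I\Wres\big(v(t)C(t)\big)\,dt .
\]
Now \eqref{eq:WresT} follows from \eqref{eq:slice} and $v=\beta^2V$.
\end{proof}

\subsection{The other residues}\label{ss:parity}

\begin{lemma}\label{lem:ck}
For integers $k\geqslant1$, set $c_k=\Wres T_+^k+\Wres T_-^k$. Then $c_d=d\,w(V)$, and $c_k=0$ if $d-k$ is odd.
\end{lemma}

\begin{proof}
The operator $T_\pm^d$ has order $-d$ and principal symbol $\ell_\pm^d$. By homogeneity,
\[
\int_{|\xi|=1}\ell_\pm^d\,d\xi=d\,\vol\{\xi\mid\ell_\pm(x,\xi)>1\}.
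\]
This gives the value of $c_d$.

For a symbol $a\sim\sum a_j$, where $a_j$ is homogeneous of integer degree $j$, define
\[
a^\flat\sim\sum(-1)^ja_j(x,-\xi).
\]
The formulas for composition and for changes of coordinates show that $\flat$ is a well-defined automorphism of the algebra of operators of integer order, modulo smoothing operators. It fixes differential operators, and $\Wres Q^\flat=(-1)^d\Wres Q$.

By the uniqueness in Lemma \ref{lem:B}, $B_\pm^\flat\equiv B_\mp$, and so $C^\flat\equiv-C$. Therefore $-Y_+^\flat$ solves the problem \eqref{eq:heis} for $B_-$ modulo smoothing operators. By Duhamel's formula, $-Y_+^\flat\equiv Y_-$. Hence $T_-\equiv-T_+^\flat$ and $\Wres T_-^k=(-1)^{k+d}\Wres T_+^k$.
\end{proof}

\section{Zeta functions of weakly elliptic operators}\label{s:deg}

\subsection{Mellin transform and perturbations}
We call a function \emph{negligible} if it is holomorphic in $\Re\alpha>0$ and, for all $\varepsilon>0$, it is $O(e^{\varepsilon|\Im\alpha|})$ in each strip $0<a\leqslant\Re\alpha\leqslant b$. We write $f\doteq f'$ if $f-f'$ extends to a negligible function.

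In this section, $z$ ranges over a sector $|\arg z|\leqslant\vartheta$, where $\vartheta<\pi$ is arbitrary, and constants may depend on $\vartheta$. In such a sector, $|x+z|\geqslant c(x+|z|)$ for all $x\geqslant0$. For $0\leqslant X\in\fS_p$ and an integer $L>p$, we set
\[
\Theta_X(z)=\Tr\big(X(X+z)^{-1}\big)^L .
\]
The Euler beta function is denoted by $\mathrm B$.

\begin{lemma}\label{lem:mellin}
Let $X,Y\geqslant0$ belong to $\fS_p$.
\begin{enumerate}
\item Suppose that for all $\vartheta<\pi$ and $\varepsilon>0$, as $z\to0$,
\[
\Theta_X(z)-\Theta_Y(z)=\sum_{1\leqslant k\leqslant p}\mathrm B(k,L-k)\,a_k\,z^{-k}+O(|z|^{-\varepsilon}).
\]
Then $\Tr X^\alpha-\Tr Y^\alpha\doteq\sum_ka_k/(\alpha-k)$.
\item If $X-Y\in\fS_0$, then $\Tr X^\alpha\doteq\Tr Y^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\Theta_X(z)=O(\min(|z|^{-p},|z|^{-L}))$. For $p<\Re\alpha<L$, the spectral theorem and a rotation of the contour give
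\[
\mathrm B(\alpha,L-\alpha)\Tr X^\alpha=\int_0^{e^{\pm i\vartheta}\infty}z^{\alpha-1}\Theta_X(z)\,dz .
\]
Subtract the same formula for $Y$, split the integral at $|z|=1$, and integrate the terms $z^{-k}$ explicitly. This continues the difference to $0<\Re\alpha<L$, with simple poles at $\alpha=k$ of residue $\mathrm B(k,L-k)a_k$.

Choosing the sign $\pm$ to be that of $\Im\alpha$, we see that the continuation is $O(e^{-\vartheta|\Im\alpha|})$ in closed substrips, away from the poles. The beta function has no zeros there, and by Stirling's formula its modulus is at least $ce^{-\pi|\Im\alpha|}$. Since $\vartheta<\pi$ is arbitrary, the claim follows.

(2) The operator $D=X(X+z)^{-1}-Y(Y+z)^{-1}$ is uniformly bounded, and it equals $z(X+z)^{-1}(X-Y)(Y+z)^{-1}$. Hence for $0<\varepsilon<1$,
\[
s_j(D)\leqslant c\min\big(1,|z|^{-1}s_j(X-Y)\big)\leqslant c|z|^{-\varepsilon}s_j(X-Y)^\varepsilon .
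\]
So $\|D\|_{\fS_1}=O(|z|^{-\varepsilon})$. Telescoping the difference of $L$-th powers, we get $\Theta_X-\Theta_Y=O(|z|^{-\varepsilon})$, and (1) applies.
\end{proof}

\subsection{Parametrix and meromorphic continuation}

\begin{proposition}\label{prop:deg}
Let $T\in\Psi^{-1}$ be a non-negative, weakly elliptic operator on a closed manifold of dimension $d$. Then
\[
\Tr T^\alpha\doteq\sum_{k=1}^d\frac{\Wres T^k}{\alpha-k}.
\]
\end{proposition}

\begin{proof}
Fix $L=d+1$. We say that a family of symbols or operators, indexed by $z$ with $|z|\leqslant1$, belongs to $\widetilde S^m$ or $\widetilde\Psi^m$ if each of its seminorms in the standard class $S^m_{1,0}$ is $O(|z|^{-\delta})$ for every $\delta>0$. Composition and changes of coordinates obey the usual rules in these classes, because each estimate involves only finitely many seminorms.

\step1 (The formal symbol.) We work in a chart and give $z$ the degree $-1$. Let $t\sim\sum t_j$ be the symbol of $T$, so that $t_0=\ell$, and let $\#$ denote the composition of symbols. The formal inverse $q\sim\sum q_j$ of $t+z$ is given by
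\[
q_0=\frac1{\ell+z},\qquad q_j=-q_0\sum_{\substack{|\nu|+i+k=j\\k<j}}\frac1{\nu!}\,\p_\xi^\nu t_i\;D_x^\nu q_k .
\]
Set $b=t\#q=1-zq$. Its components are $b_0=\ell/(\ell+z)$ and $b_j=-zq_j$ for $j\geqslant1$. They satisfy
\begin{equation}\label{eq:hom}
b_j(x,\varrho\xi,z)=\varrho^{-j}b_j(x,\xi,\varrho z),\qquad\varrho>0 .
\end{equation}

By induction, every $\p^\nu b_j$ other than $b_0$ is a finite linear combination of terms
\[
\frac z{\ell+z}\prod_{i=1}^m\frac{\p^{\nu_i}t_{k_i}}{\ell+z},\qquad m\geqslant1 .
\]
On $\{|\xi|=1\}$, by \eqref{eq:flat}, each of the $m$ factors is at most
\[
c\,\frac{\ell^{1-\delta}}{\ell+|z|}\leqslant c'\min\big(|z|^{-\delta},|z|^{-1}\big).
\]
The same bound holds for $b_0$. Using \eqref{eq:hom}, we conclude that for all $\xi\neq0$, all $z$ in the sector and all small $\delta>0$,
\begin{equation}\label{eq:bj}
|\p_x^\mu\p_\xi^\nu b_j(x,\xi,z)|\leqslant c\,|\xi|^{-j-|\nu|}\min\big(|z\xi|^{-\delta},|z\xi|^{-1}\big).
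\end{equation}
In particular, $\theta b_j\in\widetilde S^{-j}$, where $\theta(\xi)$ is a smooth function equal to $0$ near the origin and to $1$ for $|\xi|\geqslant1$.

\step2 (Comparison with the resolvent.) Fix a large integer $J>d$. Let $(\varphi_a)$ be a finite partition of unity subordinate to charts, and let $\psi_a$ be cutoffs equal to $1$ near $\supp\varphi_a$. Define
\[
Q_z=\sum_a\psi_a\Op\Big(\theta\sum_{j<J}b_j\Big)\varphi_a\in\widetilde\Psi^0 .
\]
The formal identity $(t+z)\#(1-b)=z$ gives $(T+z)(1-Q_z)=z+R_z$ with $R_z\in\widetilde\Psi^{-J}$. Therefore
\[
D_z:=T(T+z)^{-1}-Q_z=(T+z)^{-1}R_z .
\]

We bound $D_z$ in two ways. The first expression gives $\|D_z\|\leqslant c|z|^{-\delta}$, because $T\geqslant0$. The second gives $s_j(D_z)\leqslant c|z|^{-1-\delta}j^{-J/d}$. Summing the smaller of the two bounds over $j$ yields $\|D_z\|_{\fS_1}\leqslant c|z|^{-\delta-d/J}$. By telescoping,
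\begin{equation}\label{eq:comp}
\Theta_T(z)=\Tr Q_z^L+O\big(|z|^{-L\delta-d/J}\big).
\end{equation}

\step3 (The trace of the parametrix.) The formal symbol $b$ is the unique solution of an invariantly defined equation, so it transforms as a full symbol under changes of chart. Hence in each chart, $Q_z^L$ has symbol $\theta\sum_{j<J}e_j$ modulo $\widetilde S^{-J}$, where the $e_j$ are the components of $b^{\#L}$. They satisfy \eqref{eq:hom}, and by \eqref{eq:bj},
\[
|e_j(x,\xi,z)|\leqslant c\,|\xi|^{-j}\min\big(|z\xi|^{-\delta},|z\xi|^{-L}\big).
\]

The remainder in $\widetilde S^{-J}$ and the terms with $j\geqslant d$ contribute $O(|z|^{-\delta})$ to the trace. In the terms with $j<d$, removing the cutoff $\theta$ also costs $O(|z|^{-\delta})$. Thus
\begin{equation}\label{eq:trQ}
\Tr Q_z^L=\sum_{j<d}\sum_a\frac1{(2\pi)^d}\iint\varphi_a(x)\tr e_j(x,\xi,z)\,d\xi\,dx+O(|z|^{-\delta}).
\end{equation}
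Let $k=d-j$. Polar coordinates, \eqref{eq:hom} and a rotation of the contour give
\begin{equation}\label{eq:polar}
\int_{\rr^d}e_j(x,\xi,z)\,d\xi=z^{-k}\int_{|\xi|=1}\int_0^\infty\varrho^{k-1}e_j(x,\xi,\varrho)\,d\varrho\,d\xi .
\end{equation}

\step4 (The coefficients.) We claim that
\begin{equation}\label{eq:beta}
\int_0^\infty\varrho^{k-1}e_j(x,\xi,\varrho)\,d\varrho=\mathrm B(k,L-k)\,(t^{\#k})_j(x,\xi),
\end{equation}
where $(t^{\#k})_j$ is the component of degree $-k-j=-d$ of the symbol of $T^k$.

If $\ell(x,\xi)=0$, then by \eqref{eq:flat} all the $t_i$ vanish to infinite order at $(x,\xi)$, and both sides are zero.

If $\ell(x,\xi)>0$, then near that point $t+\varrho$ is invertible for $\#$ for all $\varrho\geqslant0$. Writing powers with respect to $\#$, we have $b^{L}=t^L(t+\varrho)^{-L}$ and $\p_\varrho(t+\varrho)^{-m}=-m(t+\varrho)^{-m-1}$. Each component of $(t+\varrho)^{-m}$, together with its derivatives, is $O(\varrho^{-m})$ as $\varrho\to\infty$. Integrating by parts $k$ times, we get, component by component,
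\[
\int_0^\infty\varrho^{k-1}\,t^L(t+\varrho)^{-L}\,d\varrho=\frac{(k-1)!}{(L-1)\cdots(L-k)}\,t^k .
\]
This is \eqref{eq:beta}.

Combining \eqref{eq:comp}--\eqref{eq:beta}, and taking $J$ large and $\delta$ small, we obtain for every $\varepsilon>0$
\[
\Theta_T(z)=\sum_{k=1}^d\mathrm B(k,L-k)\,(\Wres T^k)\,z^{-k}+O(|z|^{-\varepsilon}).
\]
We conclude by Lemma \ref{lem:mellin}(1) with $Y=0$ and $d<p<d+1$.
\end{proof}

\section{Residues of the eigenvalue zeta function}\label{s:proofs}

\subsection{Symmetric operators}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:weak} and \ref{lem:F}, the operators $X_\pm$ are non-negative and weakly elliptic, and $\Wres X_\pm^k=\Wres T_\pm^k$. They belong to $\fS_p$ for all $p>d$, hence so does $K$. This gives the convergence of $\zeta_V$ for $\Re\alpha>d$.

We apply Lemma \ref{lem:mellin}(2) twice, using Lemma \ref{lem:F}, and then Proposition \ref{prop:deg}:
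\begin{align*}
\zeta_V(\alpha)=\Tr(K^2)^{\frac\alpha2}&\doteq\Tr(FF^*)^\alpha=\Tr(F^*F)^\alpha\\
&\doteq\Tr X_+^\alpha+\Tr X_-^\alpha\doteq\sum_{k=1}^d\frac{c_k}{\alpha-k}.
\end{align*}
The numbers $c_k$ are given by Lemma \ref{lem:ck} and Proposition \ref{prop:res}. This proves the statements on poles and residues.

Finally,
\[
\sum_je^{-\tau/|\lambda_j|}=\frac1{2\pi i}\int_{\Re\alpha=n}\Gamma(\alpha)\,\tau^{-\alpha}\,\zeta_V(\alpha)\,d\alpha .
\]
The exponential decay of $\Gamma$ dominates the growth allowed for a negligible function. So we can move the contour to $\Re\alpha=\varepsilon$, which gives \eqref{eq:heat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weyl}]
For flat weights, the claim follows from Theorem \ref{thm:main} and the Wiener--Ikehara theorem.

If $V\leqslant V'$, then $K_V=fK_{V'}f$ for a function $0\leqslant f\leqslant1$. So the singular values of $K_V$ are monotone in $V$. Moreover, $w$ is continuous for the $L^1$ norm on sets of uniformly bounded functions with support in a fixed compact set. Indeed, $w(V)$ is a multiple of the integral of $\ell_+^d+\ell_-^d$ over the cosphere bundle, and $\Phi^\pm_{t,0}$ acts on that bundle by diffeomorphisms.

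It therefore suffices to squeeze $V$ between flat weights, or zero, that are close in $L^1$. Since $V$ is Riemann integrable, there are smooth, compactly supported functions $0\leqslant f_-\leqslant V\leqslant f_+$ that are close in $L^1$. We take $f_-e^{-\varepsilon/f_-}$ and $\chi\,(f_++\varepsilon)$, where $\chi$ is a flat weight equal to $1$ on $\supp f_+$.
\end{proof}

\subsection{Partial sums}
We use the following results of H\"ormander \cite{Hor} and Duistermaat--Guillemin \cite[\S2]{DG}. They are stated there for scalar operators, and the same proofs apply to systems with scalar principal symbol.

Let $\mu_j$ be the eigenvalues of a positive elliptic operator in $\Psi^1$ with scalar principal symbol. Then $O(\mu^{d-1})$ of them lie in $[\mu,\mu+1]$. Next, let $\eta$ be an even Schwartz function such that $\widehat\eta$ equals $1$ near $0$ and has sufficiently small support. Then
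\begin{equation}\label{eq:DG}
\sum_j\eta(x-\mu_j)=\sum_{k=1}^da_kx^{k-1}+O(x^{-1}),\qquad x\geqslant1,
\end{equation}
where $a_k$ is the residue of $\sum_j\mu_j^{-\alpha}$ at $\alpha=k$.

\begin{proof}[Proof of Theorem \ref{thm:connes}]
\step1 The sum of the $N$ largest singular values is a norm, and it is bounded by the trace norm. So it changes by $O(1)$ under perturbations in $\fS_1$.

For $X,Y\geqslant0$, the Birman--Koplienko--Solomyak inequality \cite{Ando} states that $\|X^{1/2}-Y^{1/2}\|_{\fS_1}\leqslant\Tr|X-Y|^{1/2}$. Together with Lemma \ref{lem:F}(3), it gives $|K|-FF^*\in\fS_1$.

By Lemma \ref{lem:F}(2), we can thus replace $|K|$ by $X=\diag(X_+,X_-)$. Since $V$ is global, $X_\pm$ is elliptic, and after adding the projection on its kernel we can assume that it is injective. Let $\mu_j$ be the eigenvalues of $X^{-1}\in\Psi^1$, in increasing order. Applied to the two blocks, \eqref{eq:DG} holds with $a_3=3w$, $a_2=0$ and $a_1=c_1$, where $w=w(V)$.

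\step2 We show that as $\mu\to\infty$,
\begin{equation}\label{eq:riesz}
\sum_j\Big(\frac1{\mu_j}-\frac1\mu\Big)_+=\frac w2\,\mu^2+c_1\log\mu+O(1).
\end{equation}
Let $\phi$ be smooth, equal to $0$ for $x\leqslant1$ and to $1$ for $x\geqslant2$. Set $f(x)=\phi(x)(x^{-1}-\mu^{-1})$ and $f_\mu=f\,\mathbf 1_{x<\mu}$. The left-hand side of \eqref{eq:riesz} equals $\sum_jf_\mu(\mu_j)+O(1)$.

The function $\eta$ has integral $1$ and vanishing higher moments, so $|\eta*f-f|\leqslant c\langle x\rangle^{-5}$, uniformly in $\mu$. We also have $|f(y)|\leqslant c\mu^{-2}|y-\mu|$ for $y\geqslant\mu/2$. For $x\leqslant\mu$ we apply this bound to $\eta*(f-f_\mu)$, and for $x\geqslant\mu$ to $\eta*f_\mu$. This gives
\[
|\eta*f_\mu-f_\mu|(x)\leqslant c\langle x\rangle^{-5}+c\,\mu^{-2}\langle x-\mu\rangle^{-5}.
\]
A unit interval at height $x$ contains $O(x^2)$ eigenvalues, so the sum of the right-hand side over $x=\mu_j$ is $O(1)$. Finally, by \eqref{eq:DG},
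\begin{align*}
\sum_j(\eta*f_\mu)(\mu_j)&=\int f_\mu(x)\big(3wx^2+c_1+O(x^{-1})\big)\,dx\\
&=\frac w2\,\mu^2+c_1\log\mu+O(1).
\end{align*}
This proves \eqref{eq:riesz}.

\step3 We have the identity
\[
\sum_{j\leqslant N}\frac1{\mu_j}=\min_{\mu>0}\bigg(\frac N\mu+\sum_j\Big(\frac1{\mu_j}-\frac1\mu\Big)_+\bigg),
\]
and the minimum is attained at $\mu=\mu_N$, which is comparable to $N^{1/3}$. The function $N/\mu+w\mu^2/2$ has minimum $\frac32w^{1/3}N^{2/3}$, attained at $\mu=(N/w)^{1/3}$. At both points, $\log\mu=\frac13\log N+O(1)$.

Using \eqref{eq:riesz} at the first point gives a lower bound, and at the second an upper bound. We obtain
\[
\sum_{j\leqslant N}\frac1{\mu_j}=\frac32\,w^{\frac13}N^{\frac23}+\frac{c_1}3\log N+O(1).
\]
By \eqref{eq:WresT}, $c_1=(4\pi^2)^{-1}\int_MV\tr u_1\dvol$, and the theorem follows.
\end{proof}

\subsection{Non-symmetric operators and higher coefficients}
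Without positivity, we cannot use Lemma \ref{lem:mellin} to discard the smoothing error in \eqref{eq:off}. We work instead with the exact operator $\cT$, which we first have to invert.

\begin{proof}[Proof of Theorem \ref{thm:dirac}]
\step1 Let $\cT_0(m^2)$ be the operator of Proposition \ref{prop:red} for $P+m^2$. Passing from $P$ to $P+m^2$ adds $\beta^2m^2$ to $A(t)$. By the Dyson series, $\cT_0(m^2)$ is an entire family of bounded operators from $L^2\oplus H^{-1}$ to $H^1\oplus L^2$. It is conjugate to an operator with principal symbol $\diag(\ell_+,-\ell_-)$, where $\ell_\pm>0$. So it is Fredholm of index zero.

To find one value for which it is injective, consider $P+D_\theta^2$ on $M\times\mathbb S^1$, with the same weight. Null geodesics of this spacetime project to inextendible causal geodesics of $M$, which meet $\{V>0\}$. So the corresponding operator $\cT_0$ is again Fredholm, and has finite-dimensional kernel. On the Fourier mode $e^{ik\theta}$ it acts as $\cT_0(k^2)$. Hence $\cT_0(k^2)$ is injective for all large integers $k$.

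By the analytic Fredholm theorem, $\cT_0(m^2)$ is invertible outside a discrete set.

\step2 Fix $m^2$ outside that set. Then $\cT^{-2}\in\Psi^2$ is invertible and elliptic, with positive definite principal symbol. By Proposition \ref{prop:red}, its eigenvalues are the $\lambda_j^{-2}$.

By Seeley's theory \cite{Seeley}, all but finitely many of them lie in any given sector around the positive axis. Furthermore, for a suitable choice of spectral cut, the complex powers of $Q=(\cT^{-2})^{1/2}\in\Psi^1$ are defined. The function $\Tr Q^{-\alpha}$ continues meromorphically to $\cc$, with at most simple poles at integers $k\leqslant d$, and its residue at $k$ is $\Wres Q^{-k}$ \cite{Gui85,Wod}. By Lidskii's theorem, it equals $\zeta_V(\alpha)$ for $\Re\alpha>d$. The choice of branch affects finitely many terms, hence not the poles.

\step3 The operators $Q^{-1}$ and $\diag(T_+,T_-)$ have the same positive definite principal symbol $\mathsf s$. By \eqref{eq:off}, they have the same square modulo smoothing operators. If their difference were not smoothing, its leading symbol $y\neq0$ would satisfy $\mathsf sy+y\mathsf s=0$, which is impossible.

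Thus $\Wres Q^{-k}=c_k$ for $k\geqslant1$. We conclude by Proposition \ref{prop:res} and Lemma \ref{lem:ck}, neither of which uses symmetry.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We apply Theorem \ref{thm:main} or Theorem \ref{thm:dirac} on the globally hyperbolic spacetime $M\times(\rr/2\pi\zz)^q$, of even dimension $2l+2$. We take the operator $P+m^2+\sum_iD_{\theta_i}^2$ and the pull-back of $V$, which is again flat or global.

By Fourier series, the operator \eqref{eq:K} is the direct sum over $k\in\zz^q$ of the operators $K_V$ associated with $P+m^2+|k|^2$. The flat factor does not change the Hadamard coefficients on the diagonal. The $l$-th coefficient of $P+m^2$ is
\[
\sum_{j\leqslant l}\frac{(-m^2)^{l-j}}{(l-j)!}\,u_j .
\]
The formula now follows from \eqref{eq:main}. Its right-hand side is a polynomial in $m^2$ whose coefficients are the integrals $\int_MV\tr u_j\dvol$, $j\leqslant l$, up to non-zero factors. Since $l$ can be taken arbitrarily large, the last assertion follows.
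\end{proof}

\end{document}
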